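\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{defn}{Definition}[section]
\newtheorem{lem}[defn]{Lemma}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{rem}[defn]{Remark}
\newtheorem{assu}[defn]{Assumption--Definition}
\newtheorem{nota}[defn]{Notation}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf Q}
\newcommand{\pp}{\mathbf P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\ep}{\varepsilon}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\length}{\operatorname{length}}
\newcommand{\proof}{\noindent{\bf Proof:}\ }
\newcommand{\qed}{\hfill$\diamond$\par\medskip}

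\begin{document}

\title{Self-correspondences of surfaces of general type with $K^2<6\chi$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $S$ be a minimal complex surface of general type with $K^2_S\le (6-\ep)\chi(\OO_S)$. We prove that there is a number $N$, depending only on $\ep>0$, such that either $S$ has a self-correspondence, other than the diagonal, of degree $\le N$ over both factors, or the rational curves of $S$ of canonical degree $\le N$ cannot be contracted simultaneously. The constant $6$ is optimal. Nothing is assumed about the irregularity, the fundamental group or the canonical map of $S$.
\end{abstract}

\section{Introduction}

Let $S$ be a minimal complex surface of general type, with invariants $K^2$ and $\chi$. When the ratio $K^2/\chi$ is small, one expects $S$ to carry a special geometric structure. The model statement goes back to Castelnuovo: if $K^2<3p_g-7$, then $S$ is a double cover of a ruled surface (see \cite{beauville}). Reid \cite{quadrics} conjectured that surfaces with $K^2\le(4-\ep)\chi$ and $\chi$ large have a pencil of bounded genus. Above the line $K^2=4\chi$ such pencils need not exist, as one sees from the cyclic covers of the plane, whose ratios $K^2/\chi$ accumulate at $6$.

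The region $K^2<6\chi$, that is $c_1^2<c_2$, has been studied in depth for surfaces of maximal Albanese dimension. These satisfy $K^2\ge 4\chi$ by \cite{pardini}, and if $K^2<\frac92\chi$ then their Albanese map is composed with an involution by \cite{luzuo}. If the Albanese map is birational, then $K^2\ge5\chi$ by \cite{bps}; the sharp bound $K^2\ge 6\chi$, conjectured in \cite{reid}, has just been obtained by Du and Ling \cite{duling}. All these proofs use the \'etale covers given by the Albanese variety. For regular surfaces we know of no published structure theorem in the range $4\chi\le K^2<6\chi$.

The problem considered here is to find out what forces an arbitrary surface into the region $K^2<6\chi$. By a {\em self-correspondence} of $S$ we mean an irreducible surface $Y\subset S\times S$, different from the diagonal, that dominates both factors; its {\em degrees} are those of the two projections. For instance, a nontrivial automorphism gives a self-correspondence of degrees $1$, and a rational map of degree $n\ge 2$ onto a surface gives one of degrees $\le n-1$. Our answer is the following:

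\begin{thm}\label{intro1}
For every $\ep>0$ there is an integer $N$ with the following property. If $S$ is a minimal surface of general type with $K^2\le(6-\ep)\chi$, then either:

i) $S$ has a self-correspondence of degrees $\le N$; or

ii) the intersection matrix of the rational curves $C\subset S$ with $KC\le N$ is not negative definite.
\end{thm}

So, as long as the rational curves of small degree can be contracted, the inequality $c_1^2\ge c_2$ holds asymptotically for surfaces without self-correspondences of small degree. The statement becomes false if the hypothesis is weakened to $K^2<6\chi$ (proposition \ref{sharp}). An effective version is given in theorem \ref{main}. For irregular surfaces it yields:

\begin{cor}\label{intro2}
Let $S$ be a minimal surface of general type whose Albanese map $a\colon S\to \mathrm{Alb}(S)$ is generically finite. If $K^2<\frac{6k}{k+10}\chi$ for an integer $k\ge 24$, then $S\times_{\mathrm{Alb}(S)}S$ contains a self-correspondence of degrees $<17k^4$.
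\end{cor}

When $a$ is birational, letting $k\to\infty$ one gets back the inequality $K^2\ge6\chi$ of \cite{duling}. Two questions remain unanswered. We do not know whether alternative ii) can be omitted from theorem \ref{intro1}, nor whether the correspondence in i) can always be chosen to come from a map of bounded degree onto a surface.

The closest earlier work is \cite{duling}, where $c_1^2-c_2$ is estimated on the blow-up of $S\times S$ along the diagonal, by looking at the exceptional divisor on the fibre square of a projection to $\pp^2$. We use the same fourfold. A projection of negligible degree is not available in general, and we replace it by bicanonical divisors of $S\times S$ with high multiplicity along the diagonal. These are produced by a dimension count in the manner of Siegel's lemma. The contracted curves require a local inequality, as in \cite{duling}, proposition 3.1; ours comes from the Stein deformations of \cite{laufer} and \cite{bdo}.

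The paper is organized as follows. Section \ref{tools} contains the two cohomological estimates on which the proof rests. In section \ref{examples} we describe the examples that show that the result is sharp. In section \ref{bican} we prove that, in the absence of pencils of small genus, $|2K|$ separates many points. Section \ref{divisors} is devoted to the linear system on $S\times S$ and to its base locus, and the theorems are proven in section \ref{mainres}.
\bigskip

\noindent{\bf Notation and conventions}: the ground field is $\mathbf C$. Varieties are projective, except for the spaces obtained by contracting curves, which are regarded as complex spaces. Divisors and line bundles are used interchangeably. For a surface $S$ we write $K$ for the canonical class, $\Omega$ for the cotangent bundle, $\chi=\chi(\OO_S)$ and $c_2=12\chi-K^2$. A {\em rational curve} is an irreducible curve of geometric genus $0$, and a {\em fibration} is a morphism onto a curve with connected fibres. We set $X=S\times S$, and we denote by $\Delta\subset X$ the diagonal and by $I$ its ideal sheaf.

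\section{Exceptional curves and the diagonal}\label{tools}

We explain here how to bound from below the Euler characteristic of a sheaf of principal parts by means of a second cohomology group, and how to estimate this group.

Let $S$ be a smooth surface and let $B\subset S$ be a reduced curve, possibly empty, that has negative definite intersection matrix and contains no $(-1)$-curve. By \cite{grauert} there is a contraction $\pi\colon S\to\bar S$ of $B$ onto a normal surface. We write
$$\bar X=\bar S\times\bar S,\qquad \Pi=\pi\times\pi\colon X\to\bar X,\qquad \Sigma=\{(x,x): x\in\pi(B)\}.$$
The absence of $(-1)$-curves is used through the following result (\cite{laufer}, see also \cite{bdo}):

\begin{thm}[Laufer]\label{stein}
Let $U$ be a strictly pseudoconvex smooth complex surface without $(-1)$-curves. Then, after shrinking $U$ around its exceptional set, there is a smooth family $\cU\to T$ over a disc, whose central fibre is $U$ and whose other fibres are Stein.
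\end{thm}

By \cite{riemenschneider}, a family with strictly pseudoconvex central fibre becomes $1$-convex after shrinking. Hence the exceptional set of $U$, being the union of all the compact curves of $\cU$, can be contracted also in the threefold $\cU$.

\begin{prop}\label{local}
Let $L$ be a line bundle on $S$ with $R^1\pi_*L=0$ and let $n\ge0$. Set $\cF=I^n\otimes(L\boxtimes L)$ and $\cP=(L\boxtimes L)/\cF$. Then:

i) the sheaves $R^i\Pi_*\cF$, $i>0$, are supported on the finite set $\Sigma$;

ii) if $H^1(S,L)=0$, then $\chi(\cP)\ge -h^2(\bar X,\Pi_*\cF)$.
\end{prop}
\proof The K\"unneth formula gives
\begin{equation}\label{kunneth}
R^i\Pi_*(L\boxtimes L)=0\quad\text{for } i>0.
\end{equation}
Over the complement of the diagonal of $\bar X$ we have $\cF=L\boxtimes L$, while $\Pi$ is an isomorphism near the points of the diagonal that are not in $\Sigma$. This proves i).

Let $\cQ$ be the image of $\Pi_*(L\boxtimes L)\to\Pi_*\cP$. The quotient $\Pi_*\cP/\cQ$ has finite length by i). We claim that
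\begin{equation}\label{claim}
\length(\Pi_*\cP/\cQ)\ge\length(R^1\Pi_*\cP).
\end{equation}
This can be checked at each point of $\Sigma$, so we assume that $B$ is connected. Let $U$ be a strictly pseudoconvex neighbourhood of $B$, let $\cU\to T$ be as in theorem \ref{stein}, let $t$ be the coordinate on $T$ and let $\varpi\colon\cU\to\bar\cU$ be the contraction of $B$. For a sheaf defined near $B$, we write $H^i(B,-)$ for the direct limit of the cohomology groups on the neighbourhoods of $B$. These are stalks of higher direct images. So for a coherent sheaf on $\cU$ the group $H^1(B,-)$ has finite dimension, and $H^2(B,-)=0$ because the fibres of $\varpi$ have dimension $\le 1$. In particular $H^1(B,\OO_{\cU})\to H^1(B,\OO_U)$ is onto, and the exponential sequence shows that, after shrinking, $L|_U$ extends to a line bundle $\cL$ on $\cU$.

Consider the line bundle $\cL\boxtimes\cL$ on $\cU\times_T\cU$ and the proper map $\tilde\Pi\colon\cU\times_T\cU\to\bar\cU\times\bar\cU$. By (\ref{kunneth}), multiplication by $t$ is surjective on $R^1\tilde\Pi_*(\cL\boxtimes\cL)$, so this coherent sheaf vanishes along $t=0$ by Nakayama's lemma. It follows that every section of $L\boxtimes L$ defined near $B\times B$ extends to a section of $\cL\boxtimes\cL$.

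Let $\tilde\cP$ be the quotient of $\cL\boxtimes\cL$ by the $n$-th power of the ideal of the relative diagonal. Via the first projection it is a vector bundle on $\cU$, and it restricts to $\cP$ on $U$. So we have an exact sequence:
$$H^0(B,\tilde\cP)\to H^0(B,\cP)\to H^1(B,\tilde\cP)\stackrel{t}{\to}H^1(B,\tilde\cP)\to H^1(B,\cP)\to0.$$
Since $H^1(B,\tilde\cP)$ has finite dimension, the kernel and the cokernel of $t$ have the same dimension. Therefore the image of the first map has codimension $h^1(B,\cP)$. We have just seen that this image contains the stalk of $\cQ$, and (\ref{claim}) follows.

By the Leray spectral sequence and (\ref{claim}) we get
$$\chi(\cP)=\chi(\Pi_*\cP)-\length(R^1\Pi_*\cP)\ge\chi(\cQ)\ge-h^1(\bar X,\cQ),$$
where the last inequality holds because the support of $\cQ$ has dimension $\le2$. If $H^1(S,L)=0$, then $H^1(\bar X,\Pi_*(L\boxtimes L))=0$, and thus $H^1(\bar X,\cQ)$ injects into $H^2(\bar X,\Pi_*\cF)$.
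\qed

We turn to the second estimate. Let $\rho\colon\tilde Y\to\bar Y$ be a bimeromorphic morphism from a smooth projective surface onto a normal surface. Given a divisor $D$ on $\tilde Y$, we denote by $D^\sharp$ the numerical pull-back of $\rho_*D$ (see \cite{mumford}): it is the $\Q$-divisor that differs from $D$ by a combination of $\rho$-exceptional curves and is orthogonal to all of them. If $H$ is ample, then $H^\sharp-H$ is effective, and so $H^\sharp$ is nef and big.

\begin{defn}\label{negative}
Let $f\colon W\to\bar X$ be a morphism from a projective variety and let $M$ be a line bundle on $W$. Let $Y\subset W$ be an irreducible surface on which $f$ is generically finite, let $\tilde Y\to Y$ be a resolution and let $\tilde Y\stackrel{\rho}{\to}\bar Y\to\bar X$ be the Stein factorization. We say that $Y$ is {\em negative} if $-(M|_{\tilde Y})^\sharp$ is big.
\end{defn}

\begin{rem}\label{criterion}
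The surface $Y$ is not negative if there is a nonzero nef class $\Theta$ on $\tilde Y$, orthogonal to the $\rho$-exceptional curves, such that $\Theta M\ge0$. Taking $\Theta=H^\sharp$, we see that this is the case if, up to a combination of $\rho$-exceptional curves, $M|_{\tilde Y}$ is effective or nef.
\end{rem}

\begin{lem}\label{asymptotic}
Let $f$ and $M$ be as above and let $\cG$ be a coherent sheaf on $W$. If the support of $\cG$ has dimension $\le 2$ and contains no negative surface, then
$$h^2(\bar X,f_*(\cG\otimes M^j))=o(j^2)\quad\text{for } j\to+\infty.$$
\end{lem}
\proof We use repeatedly that an inclusion of sheaves induces a surjection on $H^2$ if its cokernel is supported in dimension $\le1$, and an isomorphism if its cokernel has finite length.

Let $Z$ be the union of the $2$-dimensional components of the support of $\cG$ on which $f$ is generically finite. The images of the other components have dimension $\le1$, so we may replace $\cG$ by the subsheaf of sections supported on $Z$. The map $f|_Z$ has only finitely many fibres of positive dimension. Hence on sheaves supported on $Z$ the functor $f_*$ is exact up to sheaves of finite length, and the number to be estimated is subadditive in short exact sequences. So we may assume that $\cG$ is a torsion free sheaf of rank $1$ on a component $Y$ of $Z$.

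Let $\nu\colon\tilde Y\to Y$ be a resolution. If $-G$ is the pull-back of a sufficiently ample divisor of $Y$, then there is an injection $\nu_*G\to\cG$. Since $\bar Y\to\bar X$ is finite, it is enough to consider $h^2(\bar Y,\rho_*\OO_{\tilde Y}(G+jM))$. By Serre duality on the normal surface $\bar Y$, this number is equal to
$$h^0\bigl(\bar Y,\OO_{\bar Y}(\rho_*(K_{\tilde Y}-G-jM))\bigr)=h^0\bigl(\tilde Y,\lfloor (K_{\tilde Y}-G)^\sharp-jM^\sharp\rfloor\bigr).$$
The last term is $o(j^2)$, because $-M^\sharp$ has volume $0$ (see \cite{pag}, \S 2.2.C).
\qed

\section{Multiple planes and surfaces in $\pp^3$}\label{examples}

We recall two classical series of surfaces with $K^2<6\chi$. The first one explains why correspondences appear in our statements, the second one why the constant $6$ does.

Let $S\to\pp^2$ be a cyclic cover of degree $n\ge2$ branched on a smooth curve of degree $nd$. The class $K$ is the pull-back of $\OO_{\pp^2}((n-1)d-3)$, and
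$$K^2=n\bigl((n-1)d-3\bigr)^2,\qquad \chi=\sum_{i=0}^{n-1}\Bigl(1+\frac{id(id-3)}{2}\Bigr).$$
For $d\to\infty$ the ratio $K^2/\chi$ tends to $12(n-1)/(2n-1)$, which takes the values $4,\frac{24}{5},\frac{36}{7},\dots$ Every curve of $S$ has canonical degree $\ge(n-1)d-3$. So for $d$ large $S$ has neither pencils of small genus nor rational curves of small degree, and its low slope is accounted for by the graphs of the covering transformations.

\begin{prop}\label{sharp}
There is no integer $N$ such that every minimal surface of general type with $K^2<6\chi$ satisfies i) or ii) of theorem \ref{intro1}.
\end{prop}
\proof Let $S\subset\pp^3$ be a very general surface of degree $d\ge6$. We have $K^2=d(d-4)^2$ and $c_2=d(d^2-4d+6)>K^2$, so that $K^2<6\chi$. By \cite{clemens}, $S$ contains no rational curve. By \cite{lm}, the product of the two degrees of any self-correspondence of $S$ is at least $(d-2)^2$. Thus both alternatives fail for $d>N+2$.
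\qed

\section{The bicanonical system}\label{bican}

In this section and in the next one we work under the following

\begin{assu}\label{hyp}
We fix an integer $k\ge24$ and we set
$$p=17k^4,\qquad \sigma=5p^2.$$
We let $S$ be a minimal surface of general type with $K^2>2\sigma^2$, having no fibration whose fibres $F$ satisfy $KF<\sigma$. A point $x\in S$ is called {\em good} if $KC\ge\sigma\mult_xC$ for every irreducible curve $C$ through $x$. We write $V=H^0(S,2K)$.
\end{assu}

We need the following inequality (\cite{el}, corollary 1.2):

\begin{prop}[Ein--Lazarsfeld]\label{EL}
Let $(C_t,x_t)$ be a one-parameter family of pointed irreducible curves on a smooth surface, such that $C_t$ is not constant and $\mult_{x_t}C_t\ge m$. Then $C_t^2\ge m(m-1)$.
\end{prop}

The next two lemmas are standard in the theory of Seshadri constants (cf. \cite{pag}, chapter 5).

\begin{lem}\label{good}
The points of $S$ that are not good lie on countably many curves. If $C$ is an irreducible curve with $KC\ge\sigma$, then all but countably many points of $C$ are good.
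\end{lem}
\proof Both statements follow if we show that only countably many irreducible curves $D$ have a point of multiplicity $m$ with $KD<\sigma m$. Assume the contrary. Then for some $m$ there is a nonconstant family of such pointed curves, so that $D^2\ge m(m-1)$ by proposition \ref{EL}. If $D^2>0$, then $D^2\ge m^2/2$ and the index theorem gives $K^2\le (KD)^2/D^2<2\sigma^2$. If $D^2=0$, then $m=1$ and the curves $D$ are fibres of a fibration, with $KD<\sigma$. Both cases are excluded by \ref{hyp}.
\qed

\begin{lem}\label{separate}
A finite subscheme of $S$ of length $\le 2p^2+p$ that is supported at good points imposes independent conditions on $V$.
\end{lem}
\proof Let $x_i$ be the points of the support and let $l_i$ be the length at $x_i$. Let $\mu\colon S'\to S$ be the blow-up of these points, with exceptional curves $e_i$. The classes $\mu^*K-\sigma e_i$ are nef, and $\sum(l_i+1)\le4p^2+2p<\sigma$. So $\mu^*K-\sum(l_i+1)e_i$ is a convex combination of these classes and of $\mu^*K$, in which $\mu^*K$ has positive coefficient; hence it is nef and big. The Kawamata--Viehweg theorem gives $H^1(S',2\mu^*K-\sum l_ie_i)=0$. Therefore $V$ maps onto $\bigoplus\OO_S/\mathfrak m_{x_i}^{l_i}$, of which the structure sheaf of the subscheme is a quotient.
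\qed

\section{Divisors and correspondences on $S\times S$}\label{divisors}

Here we construct a linear system on the blow-up of $X$ along the diagonal, and we determine the surfaces that can be negative for it.

\begin{nota}\label{notaU}
Let $S$ be as in \ref{hyp}. We denote by $\beta\colon W\to X$ the blow-up of $\Delta$ and by $E$ the exceptional divisor. So $E$ is the bundle of rank $1$ quotients of $\Omega$, and $\xi=-E|_E$ is the tautological class. We set
$$\Lambda=H^0\bigl(X,I^k\otimes(2K\boxtimes2K)\bigr)\subset V\otimes V.$$
This space is preserved by the exchange of the factors and by the diagonal action of $\Aut(S)$. For a subscheme $Z\subset X$ and a point $y\in S$, we denote by $Z_y\subset S$ the fibre over $y$ of the second projection of $Z$.
\end{nota}

\begin{lem}\label{siegel}
i) If $V'\subset V$ is a subspace of dimension $p$, then $\Lambda\cap(V'\otimes V)\ne0$;

ii) if all the elements of $\Lambda$ vanish on a subscheme $Z\subset X$, then for general $y$ the scheme $Z_y$ imposes fewer than $p$ conditions on $V$.
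\end{lem}
\proof The $5$-canonical map is birational by \cite{bombieri}, so there are $u_0,u_1,u_2\in H^0(S,5K)$ such that $u_1/u_0$ and $u_2/u_0$ are algebraically independent. Wedge product with the two forms $u_0^2\,d(u_i/u_0)\in H^0(S,\Omega(10K))$ gives an injection $\Omega\to\OO_S(11K)^{\oplus2}$, and so an injection
$$\Sym^j\Omega\otimes\OO_S(4K)\to\OO_S((11j+4)K)^{\oplus(j+1)}.$$
For $n\ge2$ one has $h^0(S,nK)=\chi+\binom n2K^2\le\binom n2\dim V$. Since $I^j/I^{j+1}=\Sym^j\Omega$, the codimension of $\Lambda$ in $V\otimes V$ is at most
$$\sum_{j=0}^{k-1}(j+1)\binom{11j+4}{2}\dim V\le\frac{121}{8}k^2(k+1)^2\dim V<p\dim V.$$
This proves i).

Notice that $\dim V>p$ by lemma \ref{separate}. Fix a basis of $V$, let $V'$ be spanned by $p$ of its elements and take $0\ne s\in\Lambda\cap(V'\otimes V)$. For general $y$, the restriction of $s$ to $S\times\{y\}$ is a nonzero element of $V'$ that vanishes on $Z_y$. There are finitely many choices for $V'$, so for general $y$ any $p$ elements of the basis become dependent on $Z_y$.
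\qed

\begin{lem}\label{dominant}
No prime divisor contained in the base locus of $\Lambda$ dominates both factors of $X$. The self-correspondences contained in this base locus are finitely many, and their union has degree $<p$ over each factor.
\end{lem}
\proof Let $Z$ be either a prime divisor that dominates both factors or a finite union of self-correspondences, and assume that $Z$ lies in the base locus. By lemma \ref{good}, the points of $Z$ whose first coordinate is not good lie on countably many subvarieties of smaller dimension. Take $y$ very general. In the first case $Z_y$ contains infinitely many good points. In the second case it consists of good points, as many as the degree of $Z$ over the second factor. On the other hand, by lemmas \ref{separate} and \ref{siegel}, $Z_y$ cannot contain $p$ good points. The bound for the first factor follows by symmetry.
\qed

\begin{prop}\label{moving}
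The moving part of $|\beta^*(2K\boxtimes2K)-kE|$ has class
$$M=\beta^*(A\boxtimes A)-rE,$$
where the integer $r$ and the divisor $A$ satisfy:

i) $k\le r<p$;

ii) $A$ is nef and $2K-A$ is effective;

iii) $AC\ge2p^2$ for every irreducible curve $C$ with $KC\ge\sigma$, and $A^2\ge2p^2$.
\end{prop}
\proof The space of sections of the system is $\Lambda$, which is nonzero by lemma \ref{siegel}. By lemma \ref{dominant} and by symmetry, the fixed part is
$$(r-k)E+\beta^*(\Phi\times S+S\times\Phi)$$
for some $r\ge k$ and some effective divisor $\Phi$ of $S$. We set $A=2K-\Phi$. If $C$ were a fixed component of $|A|$, then $\beta^*(C\times S)$ would be a fixed component of $|M|$. So $A$ is nef and ii) holds.

Apply lemma \ref{siegel} ii) to the scheme defined by $I^r$. Its fibre over $y$ is defined by $\mathfrak m_y^r$, and so it contains a subscheme of length $r$. Taking $y$ good, we get $r<p$ from lemma \ref{separate}.

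Next apply lemma \ref{siegel} ii) to $\Phi\times S$: we find that the subspace $H^0(S,A)\subset V$ has codimension $<p$. If $KC\ge\sigma$, then by lemmas \ref{good} and \ref{separate} the restriction of $V$ to $C$ has dimension $\ge2p^2+p$. Hence the restriction of $H^0(S,A)$ to $C$ has dimension $\ge2p^2+1$, and this implies $AC\ge2p^2$. Finally, choose a curve of $|A|$ through a good point and let $C$ be a component containing this point. Then $KC\ge\sigma$, and $A^2\ge AC\ge2p^2$.
\qed

\begin{prop}\label{surfaces}
Let $S$ be as in \ref{hyp}, with Albanese map $a$. Assume that the rational curves $C\subset S$ with $KC<\sigma$ have negative definite intersection matrix, and let $B$ be their union. Define $\Pi$ as in section \ref{tools} and set $f=\Pi\circ\beta\colon W\to\bar X$.

If $Y\subset W$ is negative with respect to $f$ and $M$, then $\beta(Y)$ is a self-correspondence contained in the base locus of $\Lambda$, and $a(x)=a(y)$ for every $(x,y)\in\beta(Y)$.
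\end{prop}
\proof We keep the notation of definition \ref{negative}, and we rule out all the other possibilities by means of remark \ref{criterion}. To begin with, $Y$ lies in the base locus of $|M|$, since otherwise $M|_{\tilde Y}$ would be effective.
\medskip

\noindent{\em Case A:} $Y\subset E$.

\noindent As $f$ is generically finite on $Y$, the surface $Y$ dominates $\Delta\cong S$. We have $M|_E=r\xi+2A$. By Miyaoka's generic semipositivity theorem \cite{miyaoka}, the cotangent bundle of a non-uniruled surface is nef on a general curve of $|mH|$, for $H$ ample and $m\gg0$. So $\xi\cdot H\cdot Y\ge0$ for every ample class $H$ of $S$, and by continuity for every nef class. Let $\Theta$ be the pull-back to $\tilde Y$ of a nef and big class of $S$ orthogonal to the components of $B$. Every $\rho$-exceptional curve is mapped to a point or into $B$, so it is orthogonal to $\Theta$. Since $\Theta M\ge0$, the surface $Y$ is not negative.
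\medskip

\noindent{\em Case B:} $Y\not\subset E$.

\noindent Then $Y_0=\beta(Y)$ is a surface different from $\Delta$. The class $A\boxtimes A$ is nef, so $E|_{\tilde Y}$ must have a component that is not $\rho$-exceptional. In other words, $Y_0$ contains the diagonal of $C\times C$ for some irreducible curve $C\not\subset B$. It follows that each of the two projections of $Y_0$ is equal to $C$ or to $S$. Let $\tilde C$ be the normalization of $C$.
\medskip

\noindent{\em Case B1:} $Y_0=C\times C$.

\noindent Here $\bar Y=\tilde C\times\tilde C$ and $\rho_*M=A\boxtimes A-r\Delta_{\tilde C}$. If $C$ is rational, then $KC\ge\sigma$ because $C\not\subset B$. So $AC>r$ by proposition \ref{moving} and $\rho_*M$ is ample. If $C$ is not rational, let $\Theta$ be the pull-back of an ample class via the difference map from $\tilde C\times\tilde C$ to the Jacobian. Then $\Theta$ is nef, nonzero and orthogonal to $\Delta_{\tilde C}$, and so $\Theta M\ge0$. In neither case is $Y$ negative.
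\medskip

\noindent{\em Case B2:} one projection of $Y_0$, say the first, is $C$ and the other is $S$.

\noindent Let $F$ be a connected component of a general fibre of $\tilde Y\to\tilde C$. The curve $F$ is nef. It is orthogonal to the $\rho$-exceptional curves, which lie in fibres since $C\not\subset B$. It maps birationally onto a curve $\{c\}\times D$, and
$$MF=AD-rm,\qquad m=\mult_cD.$$
The curves $D$ sweep out $S$, so they pass through good points. Hence $KD\ge\sigma$ and $AD\ge2p^2$, which gives $MF>0$ if $m\le1$. If $m\ge2$, then $D^2\ge m^2/2$ by proposition \ref{EL}, and the index theorem gives $AD\ge\sqrt{A^2D^2}\ge pm>rm$. So $Y$ is not negative.
\medskip

\noindent{\em Case B3:} $Y_0$ dominates both factors.

\noindent Then $Y_0$ is a self-correspondence contained in the base locus of $\Lambda$. The map $a$ contracts the rational curves, so the map $(x,y)\mapsto a(x)-a(y)$ contracts the $\rho$-exceptional curves of $\tilde Y$. It also sends $E|_{\tilde Y}$ to $0$. If it were not constant, the pull-back $\Theta$ of an ample class would satisfy $\Theta M=\Theta\cdot(A\boxtimes A)\ge0$, and $Y$ would not be negative. So the map is constant, and its value is $0$ since $Y_0$ meets $\Delta$.
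\qed

\section{The main results}\label{mainres}

We can now prove the effective form of our result:

\begin{thm}\label{main}
Let $k\ge24$ be an integer and set $p=17k^4$, $\sigma=5p^2$. Let $S$ be a minimal surface of general type with
$$K^2<\frac{6k}{k+10}\,\chi.$$
Then at least one of the following holds:

a) $K^2\le2\sigma^2$;

b) $S$ has a fibration of genus $g$ with $2g-2<\sigma$;

c) $S\times_{\mathrm{Alb}(S)}S$ contains a nonempty union $Z$ of self-correspondences, which has degree $<p$ over each factor and is invariant under the diagonal action of $\Aut(S)$;

d) the intersection matrix of the rational curves $C\subset S$ with $KC<\sigma$ is not negative definite.
\end{thm}

We first deduce from it the statements of the introduction.
\medskip

\noindent{\bf Proof of theorem \ref{intro1}:} Choose $k\ge\max(24,60/\ep)$, so that $6-\ep<\frac{6k}{k+10}$, and set $N=50\sigma^2$. Cases c) and d) of theorem \ref{main} give i) and ii), respectively. In case a), a general net in $|5K|$ gives a map of degree $\le25K^2\le N$ onto $\pp^2$. In case b), let $\Gamma$ be the base of the fibration: the quotient of two independent differentials of the generic fibre gives a rational map of degree $\le2g-2<N$ onto $\Gamma\times\pp^1$. These maps are not birational, since $S$ is of general type. So their fibre squares contain a self-correspondence of degrees $\le N$.
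\qed

\noindent{\bf Proof of corollary \ref{intro2}:} Let $S_n\to S$ be the connected \'etale Galois cover obtained by base change with the multiplication by $n$ on $\mathrm{Alb}(S)$, and let $a_n\colon S_n\to\mathrm{Alb}(S)$ be the induced map. The ratio $K^2/\chi$ is the same for $S_n$ and for $S$. Fix an ample class $H$ on $\mathrm{Alb}(S)$ and $\delta>0$ such that $K_S-\delta a^*H$ is big. Then $K_{S_n}-\delta n^2a_n^*H$ is big, so the fibres of any fibration of $S_n$ have canonical degree $\ge\delta n^2$. Thus a) and b) fail for $S_n$ when $n$ is large. Case d) fails too, because the generically finite map $a_n$ contracts all the rational curves.

So there is $Z\subset S_n\times S_n$ as in c). Since $Z$ is invariant under the Galois group of $S_n\to S$, its image in $S\times_{\mathrm{Alb}(S)}S$ has degree $<p$ over each factor. No component of $Z$ maps to the diagonal, because two points of $S_n$ with the same images in $S$ and under $a_n$ are equal.
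\qed

\noindent{\bf Proof of theorem \ref{main}:} We assume that a), b), c) and d) all fail, and we show in three steps that $K^2\ge\frac{6k}{k+10}\chi$. Assumption \ref{hyp} holds, and we use the notation of section \ref{divisors}. The curve $B$ of proposition \ref{surfaces} contains no $(-1)$-curve, since $S$ is minimal, so the results of section \ref{tools} apply to it. For $j\ge0$ we set
$$L_j=K+jA,\qquad \cF_j=I^{rj}\otimes(L_j\boxtimes L_j),\qquad \cP_j=(L_j\boxtimes L_j)/\cF_j.$$
The divisor $A$ is nef and big by proposition \ref{moving}. So the Kawamata--Viehweg theorem and its relative version give $H^1(S,L_j)=0$ for $j\ge1$ and $R^1\pi_*L_j=0$ for $j\ge0$.
\medskip

{\bf Step 1:} {\em $W$ contains no negative surface.}

\noindent Let $Z$ be the union of the self-correspondences that lie both in the base locus of $\Lambda$ and in $S\times_{\mathrm{Alb}(S)}S$. It is invariant under $\Aut(S)$, and it has degree $<p$ over each factor by lemma \ref{dominant}. Since c) fails, $Z$ is empty, and we conclude by proposition \ref{surfaces}.
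\medskip

{\bf Step 2:} {\em One has $h^2(\bar X,\Pi_*\cF_j)=o(j^4)$.}

\noindent Set $M_j=\beta^*(K\boxtimes K)+jM$. For $j\ge0$ we have $\beta_*M_j=\cF_j$ and $R^i\beta_*M_j=0$ for $i>0$. So, by proposition \ref{local} i), the sheaves $R^if_*M_j$, $i>0$, are supported on $\Sigma$.

The system $|M|$ has no fixed components, so it contains two divisors $D_1$ and $D_2$ without common components. Their intersection $D_{12}$ has dimension $\le2$, and there are exact sequences:
\begin{gather*}
0\to M_{j-1}\to M_j\to M_j|_{D_1}\to0,\\
0\to M_{j-1}|_{D_1}\to M_j|_{D_1}\to M_j|_{D_{12}}\to0.
\end{gather*}
The first one shows that $R^1f_*(M_j|_{D_1})$ is supported on $\Sigma$ for $j\ge1$. Hence for $j\ge2$ both sequences remain exact after applying $f_*$, up to a cokernel of finite length on the right. Writing
$$\cM_j=f_*M_j=\Pi_*\cF_j,\qquad \cM_j'=f_*(M_j|_{D_1}),\qquad \cM_j''=f_*(M_j|_{D_{12}}),$$
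we obtain
$$h^2(\cM_j)\le h^2(\cM_{j-1})+h^2(\cM'_j),\qquad h^2(\cM'_j)\le h^2(\cM'_{j-1})+h^2(\cM''_j).$$
By step 1 and lemma \ref{asymptotic} we have $h^2(\cM''_j)=o(j^2)$. Summing twice, we get $h^2(\cM'_j)=o(j^3)$ and $h^2(\cM_j)=o(j^4)$.
\medskip

{\bf Step 3:} {\em One has $c_2\le(1+\frac{20}{k})K^2$.}

\noindent By step 2 and proposition \ref{local} ii),
\begin{equation}\label{liminf}
\liminf_{j\to\infty}\ \chi(\cP_j)/j^4\ge0.
\end{equation}
The sheaf $\cP_j$ has a filtration with quotients $\Sym^i\Omega\otimes\OO_S(2K+2jA)$, $0\le i<rj$. By Riemann--Roch on $E$, the Euler characteristic of such a quotient is a polynomial in $i$ and $j$ of degree $\le3$, whose cubic part is
$$\frac16(i\xi+2jA)^3=\frac16\bigl(i^3(K^2-c_2)+6i^2j\,KA+12ij^2A^2\bigr).$$
Summing over $i$ we find
$$\chi(\cP_j)=\frac{j^4}{24}\bigl(r^4(K^2-c_2)+8r^3KA+24r^2A^2\bigr)+O(j^3).$$
Since $K$ and $A$ are nef and $2K-A$ is effective, we have $KA\le2K^2$ and $A^2\le2KA\le4K^2$. As $r\ge k\ge24$, inequality (\ref{liminf}) gives
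$$c_2-K^2\le\Bigl(\frac{16}{k}+\frac{96}{k^2}\Bigr)K^2\le\frac{20}{k}K^2.$$
By Noether's formula this means $K^2\ge\frac{6k}{k+10}\chi$, against the hypothesis.
\qed

\end{document}
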